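\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\parskip=\medskipamount
\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}
\newtheorem{examples}[definition]{Examples}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\QED}{\hfill$\Box$}
\newcommand{\prueba}{{\em Proof: }}

\begin{document}
\title{{\bf LEE CLASSES OF LOCALLY CONFORMAL SYMPLECTIC STRUCTURES ON
CLOSED MANIFOLDS}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every closed non-exact 1-form on a closed almost
symplectic manifold of dimension at least four is the Lee form of a
locally conformal symplectic structure. The homotopy class of the
structure and its twisted cohomology class can be prescribed as well.
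Earlier existence theorems, due to Eliashberg--Murphy and
Bertelson--Meigniez, require multiplying the 1-form by a large
constant. It follows that the only class in $H^1(M,\R)$ which can
fail to be a Lee class is zero.
\end{abstract}

\section{Introduction}

A locally conformal symplectic (l.c.s.) structure on a manifold $M$
is a non-degenerate 2-form $\omega$ together with a closed 1-form
$\theta$, the Lee form, such that $d\omega=\theta\wedge\omega$ (see
\cite{Va}). These structures and contact structures are the two
geometries that occur on the leaves of a Jacobi manifold
\cite{GL,Ki}. The basic invariant of an l.c.s. structure is its Lee
class $[\theta]\in H^1(M,\R)$, which vanishes exactly when $\omega$
is conformal to a symplectic form. The existence problem asks which
classes are Lee classes on a given almost symplectic manifold, that
is, on a manifold which carries a non-degenerate 2-form.

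On an open manifold every class occurs \cite{FF}. On a closed
manifold the zero class is subject to cohomological obstructions and,
in dimension four, to those found by Taubes \cite{Ta}. For a non-zero
integral class $\mu$, Eliashberg and Murphy \cite{EM} proved that
some multiple $c\mu$ is a Lee class. Bertelson and Meigniez \cite{BM}
extended this to all non-zero real classes, for $|c|$ large enough.
The constant has a geometric origin. In \cite{EM}, one cuts $M$ along
a hypersurface dual to $\mu$ and turns the result into a Liouville
cobordism. The contact form at the top is larger than the one at the
bottom by an uncontrolled factor, and the period of $c\mu$ must absorb
this factor when the two ends are glued. As far as we know, it has
remained open whether the constant can be removed, and in particular
whether arbitrarily small Lee classes always occur.

When a complex structure is fixed, there are real restrictions. The
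Lee classes of the l.c.s. forms which tame a complex surface may
reduce to a single point \cite{AD}, and the non-zero Lee classes of
locally conformally K\"ahler metrics lie in an open half-space
\cite{GO,PSY}.

In this paper we solve the existence problem for all non-zero classes.
We prove that {\em if $M$ is closed and connected, $\dim M=2n\geq4$,
and $\theta$ is a closed non-exact 1-form, then every non-degenerate
2-form on $M$ is homotopic to an l.c.s. form whose Lee form is
$\theta$} (see Theorem \ref{main}).

Our construction has a parallel in the description by Iglesias and Marrero
\cite{IM} of the leaves associated with a 1-cocycle. They showed that
the two kinds of leaves become (pre)symplectic on $M\times\R$ by a
single rule, multiplication by $e^t$. Over a contact leaf the
coordinate $t$ is a free variable. Over an l.c.s. leaf it is a
primitive of $-\theta$ on a Galois covering. We use a similar rescaling to convert
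one geometry into the other: a family of contact hypersurfaces becomes
symplectic as soon as $t$ grows fast enough across it. There are two
ways of obtaining fast growth without changing the Lee class. One can
add a large real function to $t$, or one can follow a loop which winds
many times around a cycle where $\theta$ has non-zero period. The
first way alone cannot work, because a real function has a maximum and
a minimum. We use the second one to replace these two points by solid
tori. This removes the gluing of top to bottom, and with it the
constant $c$.

The proof relies on the $h$-principles of Borman--Eliashberg--Murphy
\cite{BEM}, Eliashberg--Murphy \cite{EM} and Gromov \cite{Gr}. The
passage from leafwise contact forms to l.c.s. forms by means of a
large closed 1-form is a main tool of \cite{BM}, and the results on
handles and cobordisms below are close in spirit to \cite{BM,EM}. We
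prove them in the form that we need. Our solid torus is a conformal
relative of the mapping tori of contact contractions used by Huang
\cite{Hu} to build Liouville domains. The new point is that the same
solid torus serves both as a filling and as a cap, and that both fit
in $M$ however small the Lee class is.

Here is the plan. Section 2 fixes the notation and states the results
which we take from the literature. In Section 3 we construct two local
models, one on a solid torus (see Theorem \ref{tube}) and one on a
handle of any index other than $0$ and $2n$ (see Theorem
\ref{handle}). In Section 4 we use the second model to treat
cobordisms with an arbitrary Lee form (see Theorem \ref{cobordism}).
In Section 5 we close up such a cobordism with two copies of the first
model, and we give some examples.

\section{L.c.s. structures and contact hypersurfaces}

Throughout, $n\geq2$, all objects are of class $C^\infty$, and contact
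structures are cooriented. A homotopy {\em rel $A$} is one which is
constant on a neighbourhood of $A$. Homotopies of non-degenerate forms
are always through non-degenerate forms. A homotopy defined near a
compact set is extended to the ambient manifold by cutting off its
parameter.

\subsection{Conformal Liouville forms}

Let $\theta$ be a closed 1-form on a manifold $M$ of dimension $2n$
and put $d_\theta\beta=d\beta-\theta\wedge\beta$. Then $d_\theta^2=0$,
and we write $H^*_\theta(M)$ for the cohomology of $d_\theta$. An
l.c.s. form with Lee form $\theta$ is a non-degenerate
$d_\theta$-closed 2-form $\omega$. The leaves of $dt+\theta=0$ in
$M\times\R$ are Galois coverings of $M$, and $e^t\omega$ is symplectic
on them (see Theorem 5.3 in \cite{IM}). Replacing $t$ by $t-g$, for a
function $g$ on $M$, corresponds to the identity
\begin{equation}\label{gauge}
d_{\theta+dg}(e^g\beta)=e^g\,d_\theta\beta .
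\end{equation}

\begin{definition}
A 1-form $\lambda$ is $\theta$-Liouville if $d_\theta\lambda$ is
non-degenerate. Its Liouville field $Z$ is defined by
$i_Zd_\theta\lambda=\lambda$. If $\theta=0$, we simply say that
$\lambda$ is a Liouville form.
\end{definition}

The change $(\theta,\lambda)\mapsto(\theta+dg,e^g\lambda)$ does not
affect $Z$. We have
\begin{equation}\label{flow}
\lambda(Z)=0,\qquad {\cal L}_Z\lambda=(1+\theta(Z))\lambda,
\end{equation}
and, for every function $f$,
\begin{equation}\label{transverse}
n\,df\wedge\lambda\wedge(d\lambda)^{n-1}=df(Z)\,(d_\theta\lambda)^n .
\end{equation}
Moreover, any 1-form $\lambda$ and any function $\varphi$ satisfy
\begin{equation}\label{stretch}
\begin{array}{c}
e^{-\varphi}d_\theta(e^\varphi\lambda)=d_\theta\lambda+d\varphi\wedge\lambda,\\[4pt]
(d_\theta\lambda+d\varphi\wedge\lambda)^n=(d_\theta\lambda)^n
+n\,d\varphi\wedge\lambda\wedge(d\lambda)^{n-1}.
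\end{array}
\end{equation}
If $M$ is oriented, we say that $\lambda$ is {\em $f$-positive} at the
points where $df\wedge\lambda\wedge(d\lambda)^{n-1}>0$. This condition
only involves the restrictions of $\lambda$ to the levels of $f$, and
it implies that they are contact forms.

\subsection{Non-degenerate forms and almost contact structures}

Let $M$ be oriented. We call a 2-form $\sigma$ {\em positive} if
$\sigma^n>0$. At a point, the space of positive forms is homotopy
equivalent to $SO(2n)/U(n)$, so it is connected and simply connected.

Let $Y$ be a regular level of a function $f$. An {\em almost contact
structure} on $Y$ is a cooriented hyperplane field $\xi=\ker\alpha$
together with a non-degenerate 2-form $\tau$ on $\xi$, given up to a
positive factor, such that $df\wedge\alpha\wedge\tau^{n-1}>0$. A
positive form $\sigma$ is {\em compatible} with it if $\sigma_{|\xi}$
is a positive multiple of $\tau$. For instance, if $\lambda$ is
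$f$-positive, then any positive form $d\lambda+\beta\wedge\lambda$ is
compatible with the contact structure $\ker(\lambda_{|Y})$.

\begin{remark}\label{formal}
{\rm At a point, the almost contact structures compatible with a given
$\sigma$ correspond to the hyperplanes of $TY$ transverse to the line
$\ker(\sigma_{|TY})$. They form an affine space. Conversely, a
positive form compatible with $(\xi,\tau)$ is determined by a positive
factor, a plane complementary to $\xi$ (its $\sigma$-orthogonal) and
an area form of prescribed sign on this plane. These data form a
contractible space. Thus, on one level or on a family of levels:

{\it i)} A positive form induces almost contact structures, and these
may be prescribed near a closed set where compatible ones are given.

{\it ii)} A homotopy of these almost contact structures rel $A$ lifts
to a homotopy of compatible positive forms rel $A$.

{\it iii)} Two positive forms compatible with the same structures are
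homotopic through compatible forms, and the homotopy can be taken
constant wherever the two forms agree.}
\end{remark}

\subsection{Three $h$-principles}

A contact manifold is {\em overtwisted} if it contains a copy of the
model overtwisted disc of \cite{BEM}, with its germ of contact
structure. We call a closed ball which contains this disc in its
interior an {\em overtwisted ball}. By taking a small neighbourhood of
the model disc, we see that any two overtwisted manifolds of the same
dimension contain copies of a common overtwisted ball. The following
statement is contained in Theorems 1.1 and 1.2 of \cite{BEM} (see also
\cite{El} for dimension three).

\begin{theorem}\label{bem}\cite{BEM}
Let $Y$ be a manifold of dimension $2n-1$ and $A\subseteq Y$ be a
closed subset.

{\it i)} An almost contact structure which is contact near $A$ is
homotopic rel $A$ to a contact structure.

{\it ii)} Suppose that $Y-A$ is connected. If two contact structures
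are overtwisted on $Y-A$ and homotopic rel $A$ as almost contact
structures, then they are homotopic rel $A$ through contact
structures.

{\it iii)} Suppose that $Y$ is closed and connected. Consider a path
of almost contact structures whose endpoints are contact and which is
constant near an overtwisted disc. Then the path is homotopic, with
fixed endpoints, to a path of contact structures.
\end{theorem}

In {\it i)} we may ask for an overtwisted disc in any given open
subset of $Y-A$. It suffices to deform the structure on a small ball
into an overtwisted ball, and to add this ball to $A$.

Next, let $V$ be a compact connected manifold of dimension $2n$ whose
boundary is the disjoint union of two non-empty closed manifolds
$\partial_-V$ and $\partial_+V$. We regard them as the lowest and the
highest level of a function on $V$. We use the following case of
Theorem 1.1 of \cite{EM}.

\begin{theorem}\label{em}\cite{EM}
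Let $\xi_\pm$ be contact structures on $\partial_\pm V$ which are
overtwisted on every component, and let $\sigma$ be a non-degenerate
form on $V$ compatible with them. Then there is a Liouville form
$\lambda$ on $V$ which induces $\xi_\pm$, whose Liouville field points
inwards along $\partial_-V$ and outwards along $\partial_+V$, and such
that $d\lambda$ is homotopic to $\sigma$ through forms compatible with
$\xi_\pm$.
\end{theorem}

Finally, let $\lambda$ be a Liouville form on $V$, and let $C\subset
V$ be a compact submanifold which meets $\partial V$ transversely
along $\partial C$.

\begin{theorem}\label{gromov}\cite{Gr}
Suppose that $\dim C<n$, that $\lambda_{|C}=0$ near $\partial C$, and
that there is a monomorphism $TC\to TV_{|C}$ with $d\lambda$-isotropic
image which is the inclusion near $\partial C$. Then an isotopy of $V$
rel $\partial V$ takes $C$ to a submanifold $C'$ such that
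$\lambda_{|C'}=dh$, with $h=0$ near $\partial C'$.
\end{theorem}

This is the relative $h$-principle for isotropic immersions (see also
Chapter 16 of \cite{EMi}), applied to $C\times\{0\}$ in the contact
manifold $(V\times\R,dz-\lambda)$. Indeed, the projection to $V$ of
the resulting immersion is an immersion on which $\lambda$ is exact in
the required sense. Since $2\dim C<2n$, small Hamiltonian
perturbations of its sheets remove the double points. Since $2\dim
C+2\leq2n$, the embedding so obtained, being homotopic to $C$ rel
$\partial C$, is also isotopic to it.

\section{Two local models}

Let $T=S^1\times D^{2n-1}$, and let $s$ be the coordinate on
$S^1=\R/\Z$. For $1\leq k\leq2n-1$ and $j=2n-k$, consider the function
$Q(x,y)=-|x|^2+|y|^2$ on $\R^k\times\R^j$ and the sets
$$P_0=\{|Q|\leq1\},\qquad O=\{(x,y)\in P_0\,:\,|x|^2<2\}.$$
Note that $O$ is bounded, star-shaped and open in $P_0$. This Section
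is devoted to the next two theorems.

\begin{theorem}\label{tube}
There are a 1-form $\lambda_T$ on $T$ and a number $a_0>0$ such that:

{\it i)} $\lambda_T$ induces an overtwisted contact structure on
$\partial T$.

{\it ii)} If $|a|\geq a_0$, then $\lambda_T$ is $(a\,ds)$-Liouville.
Along $\partial T$, its Liouville field points outwards when $a<0$ and
inwards when $a>0$.
\end{theorem}

\begin{theorem}\label{handle}
For each orientation of $O$ there are a Liouville form $\lambda_O$ on
$O$, with $d\lambda_O$ positive and with Liouville field $Z$, and a
compact neighbourhood $B\subset O$ of the origin such that:

{\it i)} The frontier $\partial_vB$ of $B$ in $P_0$ is a hypersurface
made of trajectories of $Z$ which go from $\{Q=-1\}$ to $\{Q=1\}$.

{\it ii)} $dQ(Z)>0$ on $\partial_vB$ and on $B\cap\{Q=\pm1\}$.
\end{theorem}

For $k>n$, the field $Z$ cannot be gradient-like inside $B$, and we
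will obtain $\lambda_O$ from Theorem \ref{em}. To control it along
$\partial_vB$ we need a lemma, in which $V$ and $C$ are as in Section
2.3.

\begin{lemma}\label{tangent}
Let $\lambda$ be a Liouville form on $V$ with Liouville field $Z$.
Suppose that $\lambda_{|C}=dh$, and let $X$ be a vector field on $C$.
Then there is a function $H$ on $V$ such that the Liouville field of
$\lambda+dH$ equals $X$ at the points of $C$. If $h=0$ and $X=Z$ near
$\partial C$, then $H$ can be chosen to vanish near $\partial V$.
\end{lemma}
\prueba Since $C$ is isotropic, the field of covectors
$\beta=i_Xd\lambda-\lambda$ along $C$ restricts to $-dh$ on $TC$.
Hence there is a function $H$ with $H=-h$ and $dH=\beta$ at the points
of $C$: take it affine on the fibres of a tubular neighbourhood and
cut it off. Then $i_Xd\lambda=\lambda+dH$ along $C$. Under the last
hypothesis, both $h$ and $\beta$ vanish near $\partial C$, and $H$
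vanishes near $\partial V$.\QED

{\it Proof of Theorem \ref{tube}:} Let $E=\R^{2n-1}$ and let
$\delta:E\to E$ be the dilation $\delta(x)=e\,x$. The quotient
$Y=(E-\{0\})/\delta$ is diffeomorphic to $S^1\times S^{2n-2}$. A
constant almost contact structure $\zeta_0$ on $E$ is invariant under
$\delta$, so it descends to $Y$. By Theorem \ref{bem}, there is a
homotopy $\zeta_u$, $u\in[0,1]$, from it to an overtwisted contact
structure $\zeta_1=\ker\alpha$ on $Y$. We denote the lifts to
$E-\{0\}$ by the same letters.

Choose a function $\chi:\R\to[0,1]$ equal to $0$ on $(-\infty,0]$ and
to $1$ on $[1,\infty)$. For $R\in\R$, define an almost contact
structure on $E$ by
$$F_R(x)=\zeta_{\chi(\log|x|-R)}(x).$$
It equals $\zeta_0$ near the origin and $\zeta_1$ where $|x|\geq
e^{R+1}$. Moreover, $\delta^*F_R=F_{R-1}$.

An overtwisted ball of $Y$ lifts to $E-\{0\}$, and a power of $\delta$
moves the lift into $\{|x|<1\}$. Fix $R$ so negative that this lift
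lies in $\{e^{R+2}<|x|<1\}$, and put $A_0=\{|x|\geq e^{R+2}\}$. By
Theorem \ref{bem} {\it i)}, $F_R$ is homotopic rel $A_0$ to a contact
structure $\xi_0$. Then $\xi_1=\delta^*\xi_0$ is homotopic rel $A_0$
to $F_{R-1}$, and hence, through the family $F_{R-u}$, to $\xi_0$.
Both $\xi_0$ and $\xi_1$ are overtwisted in $\{|x|<1\}$. So Theorem
\ref{bem} {\it ii)} gives a path of contact structures from $\xi_0$ to
$\xi_1$ which is constant near $\{|x|\geq1\}$.

We may therefore choose contact forms $\alpha_s$ on $E$, $s\in[0,1]$,
independent of $s$ near $s=0$ and near $s=1$, such that
$\alpha_1=\delta^*\alpha_0$ and $\alpha_s=\alpha$ on $\{|x|\geq1\}$.
Extend the family to $s\in\R$ by $\alpha_{s+1}=\delta^*\alpha_s$, and
regard it as a 1-form $\lambda_T$ on $\R\times E$ which vanishes on
$\partial/\partial s$. This form is invariant under
$(s,x)\mapsto(s+1,\delta^{-1}x)$. The invariant coordinate $y=e^sx$
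identifies the quotient with $S^1\times E$, and we take
$T=\{|y|\leq3\}$.

The form $\nu=ds\wedge\lambda_T\wedge(d\lambda_T)^{n-1}$ is a volume
form, and
$$(d_{a\,ds}\lambda_T)^n=(d\lambda_T)^n-na\,\nu .$$
As $T$ is compact, there is $a_0$ such that, for $|a|\geq a_0$, this
is a volume form on $T$ with the sign of $-a\nu$.

On $\{|y|\geq e\}$ we have $\lambda_T=p^*\alpha$, where $p(s,x)$ is
the class of $x$ in $Y$. The restriction of $p$ to $\partial T$ is a
diffeomorphism onto $Y$, which proves {\it i)}. Finally, put
$\rho=\log|y|=s+\log|x|$. The form $d\log|x|$ is pulled back from $Y$,
so
$$d\rho\wedge\lambda_T\wedge(d\lambda_T)^{n-1}=\nu\quad\mbox{along }\partial T.$$
By (\ref{transverse}), $d\rho(Z)$ has the sign of $-a$ along $\partial
T$. This proves {\it ii)}.\QED

{\it Proof of Theorem \ref{handle}:} The reflection of $x_1$ preserves
$Q$ and $O$, so it is enough to treat one orientation. There are two
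cases.

{\it a)} $k\leq n$. We use Weinstein's model \cite{We}. Write
$y=(y',y'')\in\R^k\times\R^{2n-2k}$, let $\omega$ be the sum of $\sum
dx_i\wedge dy'_i$ and the standard symplectic form in $y''$, and put
$$Z=-x\,\partial_x+2y'\,\partial_{y'}+\tfrac12\,y''\,\partial_{y''},
\qquad \lambda_O=i_Z\omega .$$
Then $d\lambda_O=\omega$, and $dQ(Z)>0$ away from the origin. The
function $I=|x|^4|y'|^2+|x|^2|y''|^4$ is a first integral of $Z$, its
positive values are regular, and $I\geq1/2$ on $P_0-O$. The set
$B=P_0\cap\{I\leq1/4\}$ has the required properties.

{\it b)} $k>n$, so that $1\leq j<n$. We first complete $O$ to a
cobordism. Let $S^k\subset\R\times\R^k$ have coordinates $(x_0,x')$,
and let $q=(-1,0)$. The map $x=x'/\sqrt{1+x_0}$ identifies $S^k-\{q\}$
with the ball $\{|x|^2<2\}$, and $|x|^2=1-x_0$. Thus $Q$ extends to
$S^k\times\R^j$ as $Q=x_0-1+|y|^2$. Put
$$V=\{|Q|\leq1\}\subset S^k\times\R^j,\qquad
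C=\{q\}\times\{1\leq|y|^2\leq3\}.$$
Then $V$ is a compact connected cobordism with $\partial_\pm
V=\{Q=\pm1\}$, the cylinder $C$ has dimension $j$, and $V-C=O$. We
will find a Liouville form on $V$ whose Liouville field is tangent to
$C$.

The map $((x_0,x'),y)\mapsto(e^{y_1}(x_0,x'),y_2,\ldots,y_j)$ embeds
$V$ in $\R^{2n}$ and takes $C$ into a linear subspace of dimension
$j$. Choose a linear symplectic form for which this subspace is
isotropic, and let $\sigma$ be its pull-back to $V$. The radial
primitive of $\sigma$ vanishes on $TC$. Fix a vector field $X$ on $C$
with $dQ(X)>0$. By Lemma \ref{tangent}, $\sigma$ has a primitive whose
Liouville field is $X$ along $C$. This primitive vanishes on $TC$ and
induces contact structures on $\partial_\pm V$ near $\partial C$.

By Theorem \ref{bem} {\it i)} and Remark \ref{formal}, these germs
extend to contact structures $\xi_\pm$ on $\partial_\pm V$,
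overtwisted on every component, and $\sigma$ is homotopic rel $C$ to a
form $\sigma_0$ compatible with $\xi_\pm$. Note that $C$ is
$\sigma_0$-isotropic, that $T(\partial C)$ is an isotropic subbundle
of $\xi_\pm$, and that $X$ is $\sigma_0$-orthogonal to $\xi_\pm$ along
$\partial C$.

Theorem \ref{em} now gives a Liouville form $\lambda$ on $V$, with
Liouville field $Z$, and a homotopy $\sigma_u$ of forms compatible
with $\xi_\pm$ from $\sigma_0$ to $\sigma_1=d\lambda$. By uniqueness
of collars, we may pull $\lambda$ back by an isotopy fixing $\partial
V$ pointwise and assume that $Z=X$ on $C$ near $\partial C$. Then
(\ref{flow}) shows that $\lambda_{|C}=0$ near $\partial C$.

We check the remaining hypothesis of Theorem \ref{gromov}. Along
$\partial C$, choose vectors $X_u$ which are $\sigma_u$-orthogonal to
$\xi_\pm$ and satisfy $dQ(X_u)>0$. These conditions define an open
half-plane at each point, so we can take $X_0=X_1=X$. The map which is
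the identity on $T(\partial C)$ and sends $X$ to $X_u$ is a
$\sigma_u$-isotropic monomorphism over $\partial C$. The
$\sigma_u$-isotropic monomorphisms form a fibre bundle over
$C\times[0,1]$. By the homotopy lifting property, these boundary
values extend to a family of $\sigma_u$-isotropic monomorphisms
$F_u:TC\to TV_{|C}$ in which $F_0$ is the inclusion. Then $F_1$ is
$d\lambda$-isotropic and is the inclusion along $\partial C$. Since
$C$ is $d\lambda$-isotropic near $\partial C$, we can deform $F_1$ so
that it is the inclusion near $\partial C$.

Apply Theorem \ref{gromov} and pull $\lambda$ back by the resulting
isotopy. We obtain $\lambda_{|C}=dh$, with $h=0$ near $\partial C$.
Then Lemma \ref{tangent} allows us to add to $\lambda$ an exact form,
zero near $\partial V$, so that $Z=X$ on all of $C$.

The trajectories of $Z$ in $C$ go from $\partial_-V$ to $\partial_+V$,
and $dQ(Z)>0$ near $C$. Therefore the trajectories which start in a
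small closed tubular neighbourhood of $C\cap\partial_-V$ in
$\partial_-V$ also reach $\partial_+V$. They fill a compact
neighbourhood $N$ of $C$ on which $dQ(Z)>0$. We take
$\lambda_O=\lambda_{|O}$, and we let $B$ be the closure of
$V-N$.\QED

\section{Conformal Liouville forms on cobordisms}

In this Section, $W$ is a compact connected manifold of dimension $2n$
whose boundary has exactly two components, $\partial_-W$ and
$\partial_+W$. We fix a closed 1-form $\theta$ on $W$, exact or not,
and a non-degenerate 2-form $\sigma$, which we use to orient $W$.

\subsection{Critical levels and regular levels}

Let $f$ be a Morse function on $W$. Suppose that the level $f=c$
contains exactly one critical point, and that its index $k$ satisfies
$1\leq k\leq2n-1$. Put $P=f^{-1}[c-\varepsilon,c+\varepsilon]$. If
$\varepsilon$ is small, a rescaled Morse chart identifies $O$ with an
open subset of $P$ on which $f=c+\varepsilon Q$, and $P$ contains no
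other critical point.

\begin{lemma}\label{critical}
There is a $\theta$-Liouville form $\lambda$ on $P$ such that
$d_\theta\lambda$ is homotopic to $\sigma_{|P}$, $\lambda$ is
$f$-positive along $\partial P$, and each of the levels
$f=c\pm\varepsilon$ contains an overtwisted disc.
\end{lemma}
\prueba Take $\lambda_O$, $Z$ and $B$ from Theorem \ref{handle}. Since
$O$ is contractible, $\theta=dg$ on $O$. By (\ref{gauge}),
$\lambda_B=e^g\lambda_O$ is $\theta$-Liouville, with Liouville field
$Z$. Any two positive forms on $O$ are homotopic, so we may assume
that $\sigma=d_\theta\lambda_B$ near $B$.

Let $Y$ be the level $f=c-\varepsilon$. By (\ref{transverse}),
$\lambda_B$ is $f$-positive near $B\cap Y$. Theorem \ref{bem} {\it i)}
gives a contact form $\alpha$ on $Y$ which equals $\lambda_{B|Y}$ near
$B\cap Y$, has an overtwisted disc in $Y-B$, and whose contact
structure is homotopic rel $B\cap Y$ to the almost contact structure
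induced by $\sigma$.

Let $P'$ be the closure of $P-B$ and put $Y'=P'\cap Y$. The function
$f$ has no critical points in $P'$. So we can extend $Z$ from a
neighbourhood of $\partial_vB$ to a vector field on $P'$, still
denoted by $Z$, with $df(Z)>0$. As $Z$ is tangent to $\partial_vB$,
its trajectories identify $P'$ with the product of $Y'$ and an
interval. Let $\pi:P'\to Y'$ be the projection, and define
\begin{equation}\label{extension}
\lambda=e^u\pi^*\alpha,\qquad\mbox{where }\ Z(u)=1+\theta(Z)
\ \mbox{ and }\ u_{|Y'}=0 .
\end{equation}
This is the only solution of (\ref{flow}) which restricts to $\alpha$
on $Y'$. Hence $\lambda=\lambda_B$ near $\partial_vB$, and we extend
$\lambda$ over $B$ by $\lambda_B$.

On $P'$, the form $\lambda$ is $f$-positive and $\pi$ is a
contactomorphism from each level onto $Y'$. In particular, the level
$f=c+\varepsilon$ contains an overtwisted disc. Furthermore,
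$i_Zd_\theta\lambda=\lambda$, so that
$$i_Z(d_\theta\lambda)^n=n\,\lambda\wedge(d\lambda)^{n-1}.$$
Thus $d_\theta\lambda$ is positive on $P'$, and hence on $P$. By
Theorem \ref{handle} {\it ii)}, $\lambda$ is also $f$-positive on
$B\cap\partial P$.

Finally, $\sigma$ and $d_\theta\lambda$ agree near $B$. By Remark
\ref{formal} and the choice of $\alpha$, they are homotopic along $Y$
rel $B\cap Y$. Since $P$ deformation retracts onto $Y\cup B$, they are
homotopic on $P$.\QED

Now suppose that $U=f^{-1}[c_0,c_1]$ contains no critical points, and
that its levels are connected.

\begin{lemma}\label{regular}
Let $\lambda$ be an $f$-positive 1-form near $\partial U$ with
$d_\theta\lambda=\sigma$, which induces overtwisted contact structures
on both components of $\partial U$. Then $\lambda$ extends, from a
smaller neighbourhood of $\partial U$, to an $f$-positive form on $U$,
in such a way that $\sigma$ is homotopic rel $\partial U$ to a form
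compatible with the contact structures induced by $\lambda$ on all the
levels.
\end{lemma}
\prueba Write $U=Y\times[c_0,c_1]$. The form $\sigma$ induces a path
of almost contact structures on $Y$, which near the endpoints is the
path of contact structures given by $\lambda$.

Choose copies of a common overtwisted ball $D$ in the two end
structures. Both embeddings of $D$ preserve the orientation and $Y$ is
connected, so they are isotopic. After changing the product structure
of $U$, we may assume that they coincide. The restriction of our path
to $D$ is then a loop of almost contact structures on a ball. By
Remark \ref{formal}, the space of these structures is homotopy
equivalent to $SO(2n)/U(n)$, which is simply connected. So we can
deform the path, with fixed endpoints, until it is constant near the
overtwisted disc in $D$.

By Theorem \ref{bem} {\it iii)}, the path is homotopic with fixed
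endpoints to a path of contact structures. Choose contact forms for
them which agree with $\lambda$ on the two end levels, and a 1-form on
$U$ with these restrictions. Since the contact condition is open, we
can interpolate between this form and $\lambda$ in thin collars, by a
cut-off function of $f$. The result is $f$-positive, equals $\lambda$
near $\partial U$ and defines a path in the same homotopy class. We
conclude by Remark \ref{formal} {\it ii)}.\QED

\subsection{The structure on the whole cobordism}

\begin{theorem}\label{cobordism}
Let $\lambda_0$ be a 1-form near $\partial W$ with
$d_\theta\lambda_0=\sigma$. Suppose that its Liouville field points
inwards along $\partial_-W$ and outwards along $\partial_+W$, and that
it induces overtwisted contact structures on both. Then there are a
$\theta$-Liouville form $\lambda_W$ on $W$ and a constant $\kappa>0$
such that:

{\it i)} $\lambda_W=\lambda_0$ near $\partial_-W$ and
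$\lambda_W=\kappa\lambda_0$ near $\partial_+W$.

{\it ii)} $d_\theta\lambda_W$ is homotopic to $\sigma$ through forms
which, near each boundary component, are positive constant multiples
of $\sigma$.
\end{theorem}
\prueba Choose a Morse function $f:W\to[0,1]$ with
$f^{-1}(0)=\partial_-W$ and $f^{-1}(1)=\partial_+W$. We may assume
that it has no critical points of index $0$ or $2n$, and that its
critical values are distinct and ordered according to the index (see
Theorems 4.8 and 8.1 in \cite{Mi}).

All the regular levels of $f$ are connected. Indeed, crossing a
critical point of index $k$ with $1\leq k\leq2n-2$ preserves
connectedness. This covers the levels below the critical points of
index $2n-1$. The other levels are reached from $\partial_+W$ by
crossing critical points of $-f$ of index $1$.

Let $A$ be the union of disjoint sets $P$ as in Lemma \ref{critical},
one for each critical point, and of two collars
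$f^{-1}[0,\varepsilon]$ and $f^{-1}[1-\varepsilon,1]$. We take the
collars so thin that $\lambda_0$ is $f$-positive and overtwisted on
all their levels. Define $\lambda$ on $A$ by Lemma \ref{critical} and
by $\lambda_0$, and extend it to a neighbourhood of $A$. After a
homotopy rel $\partial W$, we may assume that
$\sigma=d_\theta\lambda$ near $A$.

The closure of $W-A$ is a finite union of sets $U$ to which Lemma
\ref{regular} applies. Thus $\lambda$ extends to $W$ and is
$f$-positive on each $U$. After a further homotopy rel $A$, the form
$\sigma$ is compatible with $\lambda$ on the levels of each $U$.

Choose a non-decreasing function $h$ on $[0,1]$, zero near $0$ and
constant near $1$, such that $h'>0$ on each closed interval $f(U)$. We
take the support of $h'$ so close to these intervals that $\lambda$ is
$f$-positive on $f^{-1}({\rm supp}\,h')$. Put $\varphi=Kh(f)$, with
$K>0$, and $\omega_K=d_\theta\lambda+d\varphi\wedge\lambda$. By
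(\ref{stretch}),
$$\omega_K^n=(d_\theta\lambda)^n
+nKh'(f)\,df\wedge\lambda\wedge(d\lambda)^{n-1}.$$
On $A$, the first term is positive and the second is non-negative. On
the compact sets $U$, the second term is positive, and it dominates
the first when $K$ is large. For such $K$, the form
$\lambda_W=e^\varphi\lambda$ is $\theta$-Liouville, since
$d_\theta\lambda_W=e^\varphi\omega_K$. It satisfies {\it i)} with
$\kappa=e^{Kh(1)}$.

The forms $\omega_K$ and $\sigma$ agree outside $f^{-1}({\rm
supp}\,h')$. On this set they are both positive and compatible with
the contact structures induced by $\lambda$ on the levels. By Remark
\ref{formal} {\it iii)}, they are homotopic rel $\partial W$.
Following this homotopy by $e^{u\varphi}\omega_K$, $u\in[0,1]$, we
obtain {\it ii)}.\QED

\section{L.c.s. structures with prescribed Lee form}

The constant $\kappa$ in Theorem \ref{cobordism} is not under control.
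This does no harm if the two ends of the cobordism are closed up
separately, which is what Theorem \ref{tube} allows us to do.

\begin{theorem}\label{main}
Let $M$ be a closed connected manifold of dimension $2n\geq4$. Suppose
that $\theta$ is a closed non-exact 1-form and that $\sigma$ is a
non-degenerate 2-form on $M$. Then:

{\it i)} There is a 1-form $\lambda$ on $M$ such that
$d\lambda-\theta\wedge\lambda$ is non-degenerate and homotopic to
$\sigma$.

{\it ii)} Every class in $H^2_\theta(M)$ contains an l.c.s. form with
Lee form $\theta$ which is homotopic to $\sigma$.
\end{theorem}
\prueba {\it i)} Orient $M$ by $\sigma$, and let $\lambda_T$ and $a_0$
be as in Theorem \ref{tube}. They depend only on $n$. Since $\theta$
is not exact, it has a non-zero period on some loop. Iterating this
loop, we obtain one with period $a\geq a_0$. By general position,
there are disjoint embedded circles $\gamma_-$ and $\gamma_+$ in $M$
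with
$$\int_{\gamma_\pm}\theta=\pm a .$$
Their normal bundles are trivial because $M$ is oriented. Hence they
have disjoint tubular neighbourhoods $T_\pm$, which we identify with
$T$ so that
$$\theta=\pm a\,ds+dg_\pm\quad\mbox{on }T_\pm .$$
By (\ref{gauge}) and Theorem \ref{tube}, the forms
$\lambda_\pm=e^{g_\pm}\lambda_T$ are $\theta$-Liouville on $T_\pm$.
Composing the identifications with a reflection of $D^{2n-1}$ if
necessary, we may assume that $d_\theta\lambda_\pm$ is positive. We
extend $\lambda_\pm$ to neighbourhoods of $T_\pm$.

A solid torus retracts onto a circle, and $SO(2n)/U(n)$ is connected
and simply connected. So any two positive forms on it are homotopic,
and we may assume that $\sigma=d_\theta\lambda_\pm$ near $T_\pm$.

Let $W$ be the closure of $M-(T_-\cup T_+)$ and put $\partial_\pm
W=\partial T_\pm$. The manifolds $W$ and $\partial_\pm W$ are
connected. The Liouville field of $\lambda_-$ leaves $T_-$, so it
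enters $W$. That of $\lambda_+$ enters $T_+$, so it leaves $W$. Both
boundary components are overtwisted. Thus Theorem \ref{cobordism}
applies, and we define
$$\lambda=\lambda_-\ \mbox{ on }T_-,\qquad
\lambda=\lambda_W\ \mbox{ on }W,\qquad
\lambda=\kappa\lambda_+\ \mbox{ on }T_+ .$$
This is a smooth $\theta$-Liouville form on $M$. The homotopy in
Theorem \ref{cobordism} {\it ii)} extends over $T_\pm$ by constant
multiples of $\sigma$. Hence $d_\theta\lambda$ is homotopic to
$\sigma$.

{\it ii)} Let $\beta$ be a $d_\theta$-closed 2-form in the given
class. As $M$ is compact, if $L$ is large then
$L\,d_\theta\lambda+u\beta$ is non-degenerate for all $u\in[0,1]$. The
form $L\,d_\theta\lambda+\beta$ has the required properties.\QED

\begin{corollary}
Let $M$ be a closed connected almost symplectic manifold of dimension
at least four. The set of Lee classes of l.c.s. structures on $M$ is
$H^1(M,\R)$ if $M$ admits a symplectic form, and $H^1(M,\R)-\{0\}$
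otherwise.
\end{corollary}
\prueba The non-zero classes occur by Theorem \ref{main}. If $\omega$
is an l.c.s. form with Lee form $dg$, then $e^{-g}\omega$ is
symplectic, and a symplectic form is l.c.s. with Lee form zero.\QED

\begin{examples}
{\rm {\bf 1.- Small Lee forms on non-symplectic manifolds}

Let $N$ be a closed connected oriented 3-manifold which does not fibre
over the circle. The manifold $M=S^1\times N$ is parallelizable, hence
almost symplectic, and it has no symplectic form \cite{FV}. Its set of
Lee classes is therefore exactly $H^1(M,\R)-\{0\}$. More generally,
let $M$ be any closed connected almost symplectic manifold with
$b_1(M)>0$, and let $\theta$ be closed and not exact. Then
$\varepsilon\theta$ is a Lee form for every $\varepsilon\neq0$. So no
obstruction to symplectic structures on $M$ persists in a punctured
neighbourhood of the zero class.

{\bf 2.- Locally conformally K\"ahler manifolds}

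On a compact complex manifold of complex dimension at least two, a
non-zero class and its opposite cannot both be Lee classes of locally
conformally K\"ahler metrics \cite{GO,PSY}. By Theorem \ref{main},
both are Lee classes of l.c.s. forms in the homotopy class determined
by the complex structure. Thus this restriction comes from the
compatibility with the complex structure, and not from the underlying
topology.

{\bf 3.- Jacobi and Poisson structures}

Let $M$ and $\theta$ be as in Theorem \ref{main}, and let $\omega$ be
the l.c.s. form which it provides. Then $\omega$ defines a Jacobi
structure whose only leaf is $M$. The symplectic leaves of the
associated homogeneous Poisson structure on $M\times\R$ are the leaves
of $dt+\theta=0$ (see \cite{GL,IM}). Hence every foliation of this
kind, with $[\theta]\neq0$, is the symplectic foliation of a
homogeneous Poisson structure, as soon as $M$ is almost symplectic.

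{\bf 4.- Conformal fillings and caps}

Let $M$ be compact and connected, with connected non-empty boundary,
and let $\theta$ be closed and not exact. Suppose that $\xi$ is an
overtwisted contact structure on $\partial M$, compatible with a
non-degenerate form $\sigma$ when $\partial M$ is regarded as the
highest level. Formula (\ref{extension}), applied to an outward vector
field, gives a $\theta$-Liouville form $\lambda_0$ near $\partial M$
which induces $\xi$. By Remark \ref{formal}, we may assume that
$\sigma=d_\theta\lambda_0$ there. Now repeat the proof of Theorem
\ref{main}, removing only $T_-$. We obtain a $\theta$-Liouville form
on $M$ which induces $\xi$ and whose Liouville field points outwards.
If $\partial M$ is regarded as the lowest level and only $T_+$ is
removed, the Liouville field points inwards.}
\end{examples}

\begin{thebibliography}{99}
{\small
\bibitem{AD} V. Apostolov, G. Dloussky: On the Lee classes of locally
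conformally symplectic complex surfaces, {\em J. Symplectic Geom.},
{\bf 16} (2018), 931--958.

\bibitem{BM} M. Bertelson, G. Meigniez: Conformal symplectic
structures, foliations and contact structures, {\em arXiv:2107.08839}.

\bibitem{BEM} M.S. Borman, Y. Eliashberg, E. Murphy: Existence and
classification of overtwisted contact structures in all dimensions,
{\em Acta Math.}, {\bf 215} (2015), 281--361.

\bibitem{El} Y. Eliashberg: Classification of overtwisted contact
structures on 3-manifolds, {\em Invent. Math.}, {\bf 98} (1989),
623--637.

\bibitem{EMi} Y. Eliashberg, N. Mishachev: {\em Introduction to the
$h$-principle}, Graduate Studies in Mathematics 48, Amer. Math. Soc.,
Providence, 2002.

\bibitem{EM} Y. Eliashberg, E. Murphy: Making cobordisms symplectic,
{\em J. Amer. Math. Soc.}, {\bf 36} (2023), 1--29.

\bibitem{FF} R.L. Fernandes, P. Frejlich: An $h$-principle for
symplectic foliations, {\em Int. Math. Res. Not.} (2012), 1505--1518.

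\bibitem{FV} S. Friedl, S. Vidussi: Twisted Alexander polynomials
detect fibered 3-manifolds, {\em Ann. of Math.}, {\bf 173} (2011),
1587--1643.

\bibitem{GO} G. Gentili, A. Otiman: On the existence of special
Hermitian metrics on lcK manifolds, {\em arXiv:2612.03955}.

\bibitem{Gr} M. Gromov: {\em Partial differential relations},
Springer, Berlin, 1986.

\bibitem{GL} F. Gu\'edira, A. Lichnerowicz: G\'eom\'etrie des
alg\`ebres de Lie locales de Kirillov, {\em J. Math. Pures Appl.},
{\bf 63} (1984), 407--484.

\bibitem{Hu} Y. Huang: A dynamical construction of Liouville domains,
{\em Proc. Amer. Math. Soc.}, {\bf 148} (2020), 5323--5330.

\bibitem{IM} D. Iglesias, J.C. Marrero: Lie algebroid foliations and
${\cal E}^1(M)$-Dirac structures, {\em J. Phys. A}, {\bf 35} (2002),
4085--4104.

\bibitem{Ki} A. Kirillov: Local Lie algebras, {\em Russian Math.
Surveys}, {\bf 31} (1976), 55--75.

\bibitem{Mi} J. Milnor: {\em Lectures on the $h$-cobordism theorem},
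Princeton University Press, 1965.

\bibitem{PSY} C. Pan, L. Sheng, H. You: Weight-degree positivity for
strict locally conformally K\"ahler manifolds, {\em arXiv:2612.01497}.

\bibitem{Ta} C.H. Taubes: The Seiberg--Witten invariants and
symplectic forms, {\em Math. Res. Lett.}, {\bf 1} (1994), 809--822.

\bibitem{Va} I. Vaisman: Locally conformal symplectic manifolds, {\em
Internat. J. Math. Math. Sci.}, {\bf 8} (1985), 521--536.

\bibitem{We} A. Weinstein: Contact surgery and symplectic
handlebodies, {\em Hokkaido Math. J.}, {\bf 20} (1991), 241--251.
}
\end{thebibliography}
\end{document}
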